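\documentclass[oneside,12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Cent}{Cent}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\mult}{mult}
\newcommand{\Gm}{{\mathbf G}_m}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\FF}{\mathbb F}
\newcommand{\TT}{\mathbb T}
\newcommand{\Aff}{\mathbb A}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\newtheorem{lem}{Lemma}[section]
\newtheorem{thm}[lem]{Theorem}
\newtheorem{cor}[lem]{Corollary}
\newtheorem*{thm*}{Theorem}
\numberwithin{equation}{section}

\begin{document}

\title{Odd torsion in $R$-equivalence groups of type $E_8$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
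Let $k$ be an algebraically closed field of characteristic $\neq 3$. We construct a group $G$ of type $E_8$
over $F=k(t_1,\ldots,t_5)$ which is split by a cyclic cubic extension, and such that $G(F)/R$ has an element
of order $3$. This element remains non-trivial in the Chow group of zero-cycles of a smooth compactification of $G$.
Hence $G$ does not become retract rational over any extension of degree prime to $3$.
In characteristic $0$, no other odd prime occurs in the Chow groups of zero-cycles for type $E_8$.
\end{abstract}

\section{Introduction}

Let $G$ be a simply connected absolutely almost simple group over a field $F$. If $G$ is isotropic, its
non-stable $K_1$-group, or Whitehead group, $K_1^G(F)=G(F)/E(F)$ coincides with the group $G(F)/R$ of
$R$-equivalence classes~\cite[Th.~7.2]{Gil}. By a theorem of A.~Stavrova~\cite{St}, in isotropic rank $\ge 2$ the same group
computes $K_1^G$ of every polynomial ring over $F$. The group $G(F)/R$ makes sense for anisotropic $G$ as well,
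and it is the natural replacement for $K_1^G(F)$ in that case.

It is a long-standing question whether $G(F)/R$ is always commutative; see~\cite[Question~7.5]{Gil}
and~\cite[Remark~B.4.3]{Ces}. We do not answer this question. The results below are considerably narrower: they
concern type $E_8$, and they show that the most direct approach to commutativity fails there.
The Weyl group of $E_8$ contains $-1$, so every semisimple element is geometrically conjugate to its inverse.
One may therefore expect $G(F)/R$ to have exponent $2$, which would make it commutative.
Our main result says that this is false.

For a smooth projective variety $X$, let $A_0(X)\subseteq\CH_0(X)$ be the subgroup of classes of degree $0$.

\begin{thm}\label{th:main}
Let $k$ be an algebraically closed field of characteristic $\ne 3$, and let $F=k(t_1,\ldots,t_5)$. There exist
an anisotropic group $G$ of type $E_8$ over $F$, a smooth projective compactification $X$ of $G$, and an element $\theta\in G(F)$
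of order $3$, with the following properties.

(i) The group $G$ splits over a cyclic cubic extension of $F$.

(ii) For every finite extension $E/F$ of degree prime to $3$, the class $[\theta]-[1]$ has order $3$ in $A_0(X_E)$.
In particular, $\theta$ has order $3$ in $G(E)/R$.
\end{thm}

By a theorem of S.~Wang~\cite{W}, a group $\SL_1(D)$ split by an extension of prime degree has a single
$R$-equivalence class. Theorem~\ref{th:main} shows that the same statement is false for $E_8$.
Non-trivial $R$-equivalence on simply connected groups was discovered in type $A$ by V.~Platonov~\cite{P}, and it is now known to
occur generically for $\SL_1(D)$ whenever the index of $D$ is not square-free~\cite{SK}. Spinor groups were treated by
V.~Chernousov and A.~Merkurjev~\cite{CM}. In the opposite direction, K.~\v{C}esnavi\v{c}ius~\cite{Ces} completed the proof that
$K_1^G(F)=1$ for isotropic $G$ over fields of cohomological dimension $\le 2$.
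We know of no earlier published example of odd torsion in type $E_8$.

\begin{cor}\label{cor:rat}
Let $k$, $F$, $G$ be as in Theorem~\ref{th:main}.

(i) The variety $G_E$ is not retract rational for any finite extension $E/F$ of degree prime to $3$.

(ii) There is a field extension $E/F$ such that $G(E)/R$ is infinite.

(iii) The split group $G_0$ of type $E_8$ over $k$ contains a subgroup $A\cong(\ZZ/3)^5$ whose action on $G_0$ by conjugation
is not stably linearizable. That is, there are no linear representations $W_1,W_2$ of $A$ such that
$G_0\times W_1$ is $A$-equivariantly birational to $W_2$.
\end{cor}

Part (iii) strengthens the result of N.~Lemire, V.~Popov and Z.~Reichstein~\cite{LPR} that, in characteristic $0$,
the group $E_8$ is not stably Cayley.

The next statement shows that $3$ is the only odd prime for which Theorem~\ref{th:main}~(ii) has an analogue.
Its proof uses only standard facts. A field is called \emph{$p$-special} if the degrees of all its finite extensions are powers of $p$.

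\begin{thm}\label{th:primes}
Let $G$ be a group of type $E_8$ over a field $F$ of characteristic $0$, and let $p$ be a prime.

(i) If $F$ is $p$-special, then $G(F)/R$ has exponent dividing $p$ for $p=2,3$, and is trivial for $p\ge 5$.

(ii) If $X$ is a smooth projective compactification of $G$, then $A_0(X)$ has no $p$-torsion for $p\ge 5$.
\end{thm}

The group in Theorem~\ref{th:main} is obtained by twisting $G_0$ with the generic torsor of a known
self-centralizing subgroup $A\cong(\ZZ/3)^5$; see~\cite{Gr,DE}. The construction is modelled on Platonov's example.
The group $G$ contains $\SL_1(D)/\mu_3$, where $D$ is a tensor product of two generic symbol algebras of degree $3$,
and $\theta$ is the image of a primitive ninth root of unity. The point is that this root of unity
does not become $R$-trivial in the much larger group $G$.

To prove this, we read off zero-cycles on a twisted variety from the fixed points of $A$.
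The use of fixed points of finite abelian subgroups to study torsors goes back to Z.~Reichstein and
B.~Youssin~\cite{RY}; see~\cite{ORS} for recent applications to $E_8$. Our argument is based on
the description of Chow groups of varieties with a torus action by W.~Fulton, R.~MacPherson, F.~Sottile and
B.~Sturmfels~\cite{FMSS}. It is close in spirit to O.~Haution's work~\cite{H} on fixed points of diagonalizable $p$-groups.

\section{$R$-equivalence and twisted forms}

\subsection{Basic properties of $R$-equivalence}\label{ssec:R}

Let $G$ be a connected reductive group over an infinite field $F$. An element $g\in G(F)$ is \emph{$R$-trivial} if
there is a rational map $\Aff^1_F\dashrightarrow G$ that is defined at $0$ and $1$ and takes the values $1$ and $g$ there.
The $R$-trivial elements form a normal subgroup, and $G(F)/R$ is the quotient by this subgroup.
We use the following known facts.

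\begin{itemize}
\item[(R1)] If $X$ is a projective compactification of $G$ and $g$ is $R$-trivial, then $[g]=[1]$ in $\CH_0(X)$.
\item[(R2)] Every $R$-equivalence class is Zariski dense in $G$. This follows from the unirationality of $G$.
\item[(R3)] If $G$ is a rational variety, then $G(F)/R=1$. Split groups and tori of rank $\le 2$ are rational~\cite{V}.
\item[(R4)] If $T$ is a torus split by a cyclic extension, then $T(F)/R=1$~\cite{CTS}.
\item[(R5)] If $D$ is a central simple algebra of prime degree, then every element of $\SL_1(D)(F)$ is a product of
commutators of $D^\times$~\cite{W}, and hence is $R$-trivial.
\item[(R6)] If $X$ is smooth, projective and retract rational, then $A_0(X)=0$~\cite[Lemme~1.5]{CTP}.
\end{itemize}

\subsection{The generic twist}\label{ssec:twist}

Let $p$ be a prime, let $k$ be an algebraically closed field of characteristic $\neq p$, and let $A\cong(\ZZ/p)^n$.
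Identify $A$ with the $p$-torsion subgroup of the torus $\TT=(\Gm)^n$. Then
$$
\TT/A=\operatorname{Spec}k[t_1^{\pm1},\ldots,t_n^{\pm1}],
$$
where the $t_i$ are the $p$-th powers of the coordinates on $\TT$. Set $F=k(t_1,\ldots,t_n)$.

For a quasi-projective $k$-variety $Y$ with an action of $A$, put
$$
\cY=(Y\times\TT)/A,
$$
where $A$ acts diagonally. The quotient map $\pi:Y\times\TT\to\cY$ is an \'etale Galois covering with group $A$.
The generic fibre ${}^\tau Y$ of $\cY\to\TT/A$ is an $F$-variety, called the \emph{generic twist} of $Y$.

Twisting preserves products, open immersions, smoothness and projectivity. Every fixed point $y\in Y^A(k)$ defines
an $F$-point of ${}^\tau Y$, which we also denote by $y$. The torus $\TT$ acts on $\cY$ through the second factor, and the
induced action on $\TT/A$ is transitive.

\section{Zero-cycles on a generic twist}

We keep the notation of \S\ref{ssec:twist}, and assume that $Y$ is projective. The goal of this section is the following lemma.

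\begin{lem}\label{lem:fixed}
Let $\nu:Y^A(k)\to\ZZ/p$ be a function with the following property.

$(*)$ If $B\subseteq A$ is a subgroup of index $1$ or $p$, and $C\subseteq Y^B$ is an irreducible closed curve,
then $\nu$ is constant on $C\cap Y^A(k)$.

Then there is a homomorphism $\Phi:\CH_0({}^\tau Y)\to\ZZ/p$ such that $\Phi([y])=\nu(y)$ for all $y\in Y^A(k)$.
\end{lem}

\subsection{Reduction to invariant cycles}

We use the following result.

\begin{thm*}\cite[Theorem~1]{FMSS}
Let a connected solvable linear algebraic group $\Gamma$ act on a scheme $\cY$ of finite type over an algebraically
closed field. Then $\CH_n(\cY)$ is the quotient of the free abelian group on the $\Gamma$-stable
closed subvarieties of dimension $n$ by the subgroup generated by the divisors of rational $\Gamma$-eigenfunctions on the $\Gamma$-stable
closed subvarieties of dimension $n+1$.
\end{thm*}

\begin{lem}\label{lem:vertical}
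The restriction map $\CH_n(\cY)\to\CH_0({}^\tau Y)$ is an isomorphism.
\end{lem}
\begin{proof}
By the localization sequence, this map is surjective, and its kernel is generated by the classes of $n$-dimensional
subvarieties $Z\subseteq\cY$ that do not dominate $\TT/A$. We show that $[Z]=0$ for every such $Z$. Choose a non-zero Laurent
polynomial $h\in k[\TT/A]$ vanishing on $Z$.

Let $\lambda:\Gm\to\TT$ be a cocharacter, and let $\cZ\subseteq\cY\times\Aff^1$ be the closure of
$$
\{(\lambda(u)z,u)\ |\ z\in Z,\ u\in\Gm\}.
$$
The fibre of $\cZ$ at $u=1$ is $Z$. Hence $[Z]=[\cZ_0]$ in $\CH_n(\cY)$, where $\cZ_0$ is the possibly empty fibre at $u=0$.
The variety $\cZ$ is stable under the transformations $(y,u)\mapsto(\lambda(v)y,vu)$, $v\in\Gm$.
Therefore every component of $\cZ_0$ is stable under $\lambda(\Gm)$. It is also stable under every
subtorus of $\TT$ that stabilizes $Z$.

For a suitable integer $N$, the function $u^Nh(\lambda(u)^{-1}t)$ is a polynomial in $u$ whose constant term $h_0(t)$ is a non-zero
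Laurent polynomial. This function vanishes on $\cZ$, so $h_0$ vanishes on $\cZ_0$. Thus no component of $\cZ_0$ dominates $\TT/A$.

Apply this construction to the $n$ coordinate cocharacters in turn. We find that $Z$ is rationally equivalent to a cycle whose
components are $\TT$-stable and do not dominate $\TT/A$. Since $\TT$ acts transitively on $\TT/A$, this cycle is zero.
\end{proof}

The irreducible components of the preimage under $\pi$ of a $\TT$-stable subvariety are again $\TT$-stable, and therefore have the form
$Z\times\TT$ with $Z\subseteq Y$. Hence, if $z$ is an $n$-cycle on $\cY$ with $\TT$-stable components, then
\begin{equation}\label{eq:z0}
\pi^*z=z_0\times\TT
\end{equation}
for a unique $A$-invariant zero-cycle $z_0$ on $Y$. The restriction of $z$ to ${}^\tau Y$ has the same degree as $z_0$.

\begin{cor}\label{cor:nopoint}
If $Y^A$ is empty, then ${}^\tau Y(F)$ is empty.
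\end{cor}
\begin{proof}
All $A$-invariant zero-cycles on $Y$ have degree divisible by $p$. By Lemma~\ref{lem:vertical} and the theorem quoted above,
the same is true for all zero-cycles on ${}^\tau Y$.
\end{proof}

\subsection{Construction of the invariant}

\begin{proof}[Proof of Lemma~\ref{lem:fixed}]
For an $n$-cycle $z$ on $\cY$ with $\TT$-stable components, set
$$
\Phi(z)=\sum_{y\in Y^A(k)}\mult_y(z_0)\,\nu(y)\in\ZZ/p,
$$
where $z_0$ is defined by~\eqref{eq:z0}. The closure in $\cY$ of the $F$-point attached to $y\in Y^A(k)$ is $\TT$-stable and has
$z_0=[y]$. So $\Phi$ takes the required value on it. By Lemma~\ref{lem:vertical} and~\cite[Theorem~1]{FMSS}, it remains
to check that $\Phi(\dv f)=0$ for every $\TT$-eigenfunction $f$ on a $\TT$-stable subvariety $\mathcal C\subseteq\cY$
of dimension $n+1$.

Let $C\times\TT$ be a component of $\pi^{-1}(\mathcal C)$, and let $A_C\subseteq A$ be the stabilizer of the curve $C$.
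The pull-back of $f$ to $C\times\TT$ is the product of a function $f_0\in k(C)^\times$ and a character of $\TT$.
This pull-back is $A_C$-invariant, so $f_0$ is an $A_C$-eigenfunction. Since $\pi$ is \'etale, for $z=\dv f$ we have
$$
z_0=\sum_{a\in A/A_C}a\cdot\dv f_0.
$$

{\bf Case 1.} Assume that $A_C\neq A$. For every $y\in Y^A(k)$ the integer
$\mult_y(z_0)=[A:A_C]\mult_y(\dv f_0)$ is divisible by $p$. Hence $\Phi(z)=0$.

{\bf Case 2.} Assume that $A_C=A$. Then $A$ acts on the normalization $q:\widetilde C\to C$, which is a smooth projective curve,
and the divisor of $f_0$ on $\widetilde C$ is $A$-invariant. Every orbit that is not a fixed point has cardinality divisible by $p$.
If one point of an orbit lies over a point $y\in Y^A(k)$, then the whole orbit does. Therefore
\begin{equation}\label{eq:sums}
\Phi(z)=\sum_{c\in\widetilde C^A}\ord_c(f_0)\,\nu(q(c))\qquad\mbox{and}\qquad
\sum_{c\in\widetilde C^A}\ord_c(f_0)\equiv 0\pmod p.
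\end{equation}
If $\widetilde C^A$ is empty, we are done. Otherwise, take $c\in\widetilde C^A$, and let $B$ be the kernel of the action of $A$ on the tangent
line at $c$. It has index $1$ or $p$. As $p$ is invertible in $k$, the group $B$ acts trivially on $\widetilde C$, so that $C\subseteq Y^B$.
By $(*)$, the value $\nu(q(c))$ is the same for all $c\in\widetilde C^A$. Now~\eqref{eq:sums} gives $\Phi(z)=0$.
\end{proof}

\section{An elementary abelian subgroup of $E_8$}

\subsection{The setting}

In this section $k$ is algebraically closed of characteristic $\ne 3$, and $G_0$ is the split group of type $E_8$ over $k$.
We identify smooth $k$-groups with their groups of $k$-points. Fix a primitive ninth root of unity $\zeta$, and put $\omega=\zeta^3$.

Let $W=k^3\otimes k^3$. The subsystem subgroup $H\subseteq G_0$ of type $A_8$ is isomorphic to $\SL(W)/\mu_3$, and
\begin{equation}\label{eq:lie}
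\Lie G_0=\Lie H\oplus\Lambda^3W\oplus\Lambda^3W^*.
\end{equation}
Let $\theta\in H$ be the image of the scalar $\zeta$. It has order $3$, and it acts on the three summands by $1$, $\omega$ and $\omega^2$.
Centralizers of semisimple elements of $G_0$ are connected~\cite[Th.~8.1]{S}, so $\Cent_{G_0}(\theta)=H$.
Recall also that the centralizer in $G_0$ of a finite abelian $3$-group is smooth, and its identity component is reductive.

Let $u=\operatorname{diag}(1,\omega,\omega^2)$, and let $v\in\SL_3(k)$ be a cyclic permutation matrix. The elements
$u\otimes1$, $v\otimes 1$, $1\otimes u$, $1\otimes v$ generate the Heisenberg group $P\subseteq\SL(W)$, which has order $3^5$, exponent $3$
and centre $\mu_3$. The commutator induces a non-degenerate alternating form $\langle\ ,\ \rangle$ on
$V=P/\mu_3\cong\FF_3^4$. Representatives of the elements of $V$ form a basis of $\End(W)$. Every non-central element of $P$ has
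the eigenvalues $1,\omega,\omega^2$, each with multiplicity $3$.

We regard $V$ as a subgroup of $H$, and set
$$
A=\langle\theta\rangle\times V\cong(\ZZ/3)^5.
$$
The preimage of $A$ in $\SL(W)$ is $\mu_9P$. Let $\nu:A\to\ZZ/3$ be the homomorphism given by
$$
\nu(\theta)=1,\qquad\nu(V)=0.
$$

\subsection{Centralizer and normalizer of $A$}

\begin{lem}\label{lem:cent}
One has $\Cent_{G_0}(A)=A$. The group $A$ is not contained in any proper parabolic subgroup of $G_0$.
\end{lem}
\begin{proof}
An element centralizing $A$ lies in $H$, and lifts to some $g\in\SL(W)$ with $[g,P]\subseteq\mu_3$.
The map $x\mapsto[g,x]$ is a character of $V$. Since $\langle\ ,\ \rangle$ is non-degenerate, after multiplying $g$ by an element of $P$ we may
assume that this character is trivial. Then $g$ is a scalar. This proves the first claim.

Suppose that $A$ lies in a proper parabolic subgroup $Q$. The Levi subgroups of $Q$ form a principal homogeneous space
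under its unipotent radical $U_Q$. Since $U_Q$ is filtered by vector groups and $|A|$ is invertible in $k$, the set $H^1(A,U_Q)$ is trivial.
Thus $A$ normalizes a Levi subgroup of $Q$, and so is contained in it. The centre of this Levi subgroup is infinite and centralizes $A$,
a contradiction.
\end{proof}

\begin{lem}\label{lem:weights}
Let $\chi$ be a character of $A$ with $\chi(\theta)\ne1$. The $\chi$-eigenspace of $\Lie G_0$ has dimension $4$ if $\chi|_V$ is trivial,
and dimension $1$ otherwise.
\end{lem}
\begin{proof}
By~\eqref{eq:lie} and duality, it is enough to decompose $\Lambda^3W$ under $V$. We compute with ordinary characters in characteristic $0$,
and with Brauer characters otherwise. The character of $\Lambda^3W$ takes the value $84$ at the identity. At every other element of $V$
its value is the coefficient of $z^3$ in
$$
\bigl((1+z)(1+\omega z)(1+\omega^2z)\bigr)^3=(1+z^3)^3,
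$$
which is $3$. So the trivial character occurs $(84+80\cdot3)/81=4$ times, and every other character occurs $(84-3)/81=1$ time.
\end{proof}

\begin{lem}\label{lem:Sp}
Every symplectic automorphism of $V$ is induced by conjugation by an element of $H$. Such an element fixes $\theta$.
\end{lem}
\begin{proof}
The group $P$ is isomorphic to $V\times\FF_3$ with the product
$(x,c)(x',c')=(x+x',\,c+c'+\frac12\langle x,x'\rangle)$. Hence a symplectic automorphism of $V$ lifts to an automorphism of $P$ that is trivial on the centre.
The module $W$ is the only irreducible representation of $P$ with its central character. So this automorphism is conjugation by an element of $\GL(W)$,
which can be rescaled to lie in $\SL(W)$. Finally, $\theta$ is central in $H$.
\end{proof}

\subsection{Main lemma}

\begin{lem}\label{lem:main}
Let $B\subseteq A$ be a subgroup of index $3$, and let $S=\Cent_{G_0}(B)^\circ$. Then $S\cap A\subseteq V$.
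\end{lem}
\begin{proof}
First we show that
\begin{equation}\label{eq:inB}
S\cap A\subseteq B.
\end{equation}
An element $a\in S\cap A$ is semisimple, so it lies in a torus $S'\subseteq S$. If $a\notin B$, then $S'$ is centralized by
$\langle B,a\rangle=A$. By Lemma~\ref{lem:cent} the torus $S'$ is then trivial, which contradicts $a\ne1$.

{\bf Case 1.} Assume that $B=V$. Then the claim is~\eqref{eq:inB}.

{\bf Case 2.} Assume that $\theta\in B$. Then $B=\langle\theta\rangle\times x^\perp$ for a non-zero $x\in V$, and $S\subseteq H$.
Let $\tilde x\in P$ be a lift of $x$, and let $P'\subseteq P$ be the preimage of $x^\perp$.
A connected subgroup of $\SL(W)$ whose commutators with $P'$ lie in $\mu_3$ centralizes $P'$. So $S$ is the image of
$\widetilde S=\Cent_{\SL(W)}(P')^\circ$.

The centralizer of $P'$ in $\End(W)$ is the algebra $k[\tilde x]$. Its elements act by arbitrary scalars $z_0,z_1,z_2$ on the three eigenspaces
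of $\tilde x$, and have determinant $(z_0z_1z_2)^3$. Therefore
$$
\widetilde S=\{(z_0,z_1,z_2)\ |\ z_0z_1z_2=1\}.
$$
This group contains $\mu_3$, so it is the full preimage of $S$. An element of $\mu_9P\cap k[\tilde x]$ has the form $\zeta^i\tilde x^j$, and
for it $z_0z_1z_2=\zeta^{3i}$. It belongs to $\widetilde S$ only if $3$ divides $i$. Hence $S\cap A\subseteq V$.

{\bf Case 3.} Assume that $\theta\notin B$ and $B\ne V$. Then $B=\ker\chi$, where $\chi(\theta)=\omega$ and
$\chi(y)=\omega^{\langle x,y\rangle}$ for all $y\in V$, with some non-zero $x\in V$.

The Lie algebra of $S$ is the sum of the eigenspaces of the characters $1,\chi,\chi^{-1}$ in $\Lie G_0$.
By Lemmas~\ref{lem:cent} and~\ref{lem:weights}, they have dimensions $0,1,1$. Thus the reductive group $S$ is a torus of rank $2$.
Conjugation by $\theta$ is an automorphism of $S$ of order $3$. By Lemma~\ref{lem:cent}, its group of fixed points is the finite group $S\cap A$.
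So $\theta$ acts on the character lattice of $S$ with characteristic polynomial $z^2+z+1$, and
$$
|S\cap A|=\det(1-\theta)=3.
$$
Let $\theta^iw$, where $w\in V$, be a generator of $S\cap A$.

For any $y\in x^\perp$, consider the symplectic transvection $\tau_y:w'\mapsto w'+\langle w',y\rangle y$ of $V$.
By Lemma~\ref{lem:Sp} it is induced by an element of $H$. This element preserves $\chi$, and hence normalizes $B$, $S$ and $S\cap A$.
As $\tau_y^3=1$, it acts trivially on the group $S\cap A$ of order $3$. So $\langle w,y\rangle=0$ for all $y\in x^\perp$,
that is, $w$ is a multiple of $x$. In particular, $\chi(w)=1$. By~\eqref{eq:inB} we have $1=\chi(\theta^iw)=\omega^i$.
Hence $\theta^i=1$, as required.
\end{proof}

\begin{lem}\label{lem:toral}
The subgroup $V$ is contained in a maximal torus of $G_0$.
\end{lem}
\begin{proof}
The reductive group $S=\Cent_{G_0}(V)^\circ$ has dimension $8$ by Lemmas~\ref{lem:cent} and~\ref{lem:weights}.
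Conjugation by $\theta$ is a semisimple automorphism of $S$ with the finite group of fixed points $S\cap A$.
Hence $S$ is solvable~\cite[Cor.~10.12]{S}, and so it is a maximal torus. On its character lattice $\theta$ has characteristic polynomial
$(z^2+z+1)^4$. Therefore $|S\cap A|=3^4$, and Lemma~\ref{lem:main} gives $S\cap A=V$.
\end{proof}

\section{Proof of the main theorems}

\subsection{A class of order $3$}

\begin{proof}[Proof of Theorem~\ref{th:main}]
Let $X_0$ be the wonderful compactification of the adjoint group $G_0$; see~\cite[\S6.1]{BK}. It is a smooth projective
$(G_0\times G_0)$-variety. Every orbit in $X_0\setminus G_0$ maps equivariantly onto $G_0/Q\times G_0/Q^-$ for
some pair of opposite proper parabolic subgroups $Q,Q^-$. Let $A$ act on $X_0$ through the diagonal, so that it acts on $G_0$ by conjugation.
By Lemma~\ref{lem:cent},
\begin{equation}\label{eq:XA}
X_0^A=G_0^A=A.
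\end{equation}

Apply the construction of \S\ref{ssec:twist} with $p=3$ and $n=5$, and set $G={}^\tau G_0$, $X={}^\tau X_0$.
Then $G$ is a group of type $E_8$ over $F$, the variety $X$ is a smooth projective compactification of $G$, and $A$ is a subgroup of $G(F)$.
The varieties of proper parabolic subgroups of $G$ are the twists ${}^\tau(G_0/Q)$. By Lemma~\ref{lem:cent} and
Corollary~\ref{cor:nopoint} they have no $F$-points, so $G$ is anisotropic.

The field $L=k(\TT/V)$ is a cyclic cubic extension of $F$. Over $L$, the cocycle defining $G$ takes values in $V$.
By Lemma~\ref{lem:toral} it takes values in a split torus, and so it is trivial by Hilbert's Theorem~90. This proves (i).

By~\eqref{eq:XA}, we can regard $\nu$ as a function on $X_0^A$. Let us check condition $(*)$ of Lemma~\ref{lem:fixed}.
There are no curves in $X_0^A$, so let $B\subseteq A$ have index $3$. Let $C\subseteq X_0^B$ be an irreducible curve containing two points $a,a'\in A$.
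Then $C\cap G_0$ is an irreducible curve in $\Cent_{G_0}(B)$, and hence lies in a single connected component of this group.
Therefore $a^{-1}a'\in\Cent_{G_0}(B)^\circ\cap A$. By Lemma~\ref{lem:main} we have $\nu(a)=\nu(a')$.

Now Lemma~\ref{lem:fixed} gives a homomorphism $\Phi:\CH_0(X)\to\ZZ/3$ with
$$
\Phi([\theta]-[1])=\nu(\theta)-\nu(1)=1.
$$
On the other hand, $X_L$ is rational, so $A_0(X_L)=0$. Hence $A_0(X)$ is killed by $[L:F]=3$.
Thus $[\theta]-[1]$ has order $3$. For a finite extension $E/F$, restriction to $E$ followed by the norm is multiplication by $[E:F]$.
So the order is still $3$ over $E$ if $[E:F]$ is prime to $3$. By (R1), the element $\theta$ is not $R$-trivial in $G(E)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:rat}]
Part (i) follows from Theorem~\ref{th:main} and (R6).

To prove (ii), let $F_m=F(G^m)$, and let $g_1,\ldots,g_m\in G(F_m)$ be the points given by the projections.
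Every $F$-point $(a_1,\ldots,a_m)$ of the smooth variety $G^m$, together with a system of local parameters,
defines a specialization homomorphism $\CH_0(X_{F_m})\to\CH_0(X)$ that sends $[g_i]$ to $[a_i]$; see~\cite[\S20.3]{F}.
Taking $a_i=\theta$ and $a_j=1$, we see that $[g_i]\ne[g_j]$ for $i\ne j$.
By (R1), the points $g_i$ lie in pairwise distinct $R$-equivalence classes over $E=\bigcup_mF_m$.

To prove (iii), note that the generic twist of a linear representation is an affine space, by Hilbert's Theorem~90. An $A$-equivariant birational map between
$G_0\times W_1$ and $W_2$ would thus make $G$ stably rational over $F$. This contradicts (i).
\end{proof}

\subsection{The other primes}

\begin{proof}[Proof of Theorem~\ref{th:primes}]
(i) By (R2), every class in $G(F)/R$ is represented by an element $g\in T(F)$, where $T$ is a maximal $F$-torus of $G$.
The Galois group acts on the root system of $T$ through a $p$-subgroup $\Gamma$ of the Weyl group, which has order
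$2^{14}\cdot3^5\cdot5^2\cdot7$.

{\bf Case 1.} Assume that $p\ge7$. Then $\Gamma$ is cyclic, and $g$ is $R$-trivial by (R4).

{\bf Case 2.} Assume that $p=2$ or $p=3$. The group $W(D_8)$ contains a Sylow $2$-subgroup of $W(E_8)$. It permutes the $105$
subsystems of type $8A_1$ that correspond to the partitions of the eight coordinates into pairs.
The group $W(E_6)\times W(A_2)$ contains a Sylow $3$-subgroup, and $E_6$ has $40$ subsystems of type $3A_2$.
Hence $\Gamma$ stabilizes a subsystem of type $8A_1$ if $p=2$, and of type $4A_2$ if $p=3$.

Let $\Lambda$ be the cocharacter lattice of $T$, and let $\Lambda'$ be the sublattice spanned by the coroots of this subsystem.
Then $p\Lambda\subseteq\Lambda'\subseteq\Lambda$. So the $p$-th power map of $T$ factors through the torus $T'$ with cocharacter lattice $\Lambda'$.
The torus $T'$ is a product of Weil restrictions of tori of rank $p-1\le 2$, and hence is rational. By (R3), the element $g^p$ is $R$-trivial.

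{\bf Case 3.} Assume that $p=5$. The group $\Gamma$ lies in the Weyl group of a subsystem of type $2A_4$. So $T$ is contained in an $F$-subgroup
$$
M=\bigl(\SL_1(D_1)\times\SL_1(D_2)\bigr)/\mu,
$$
where $D_1,D_2$ are central simple algebras of degree $5$, and $\mu\cong\mu_5$ projects isomorphically onto the centre of each factor.
The weight spaces of the centre of $M$ in $\Lie G$ are defined over $F$, so the corresponding Tits algebras are split.
This gives a relation $i[D_1]+j[D_2]=0$ in the Brauer group, with $i,j$ prime to $5$.
Thus $D_1$ and $D_2$ have the same splitting fields. If they are split, then $M$ is split, and we conclude by (R3).
So assume that they are division algebras.

Let $\delta:M(F)\to H^1(F,\mu)=F^\times/F^{\times5}$ be the connecting map. The class $\delta(g)$ has trivial image in
$H^1(F,\SL_1(D_1))=F^\times/\Nrd(D_1^\times)$. Hence it is represented by a norm from a maximal subfield $L\subseteq D_1$.
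The extension $L/F$ is cyclic, as $F$ is $5$-special, and $L$ also embeds into $D_2$.
Let $T_i\subseteq\SL_1(D_i)$ be the resulting norm one tori. The class $\delta(g)$ has trivial image in $H^1(F,T_1\times T_2)$.
Therefore $\delta(g)=\delta(t)$ for an $F$-point $t$ of the torus $(T_1\times T_2)/\mu$.
The element $t$ is $R$-trivial by (R4). The element $gt^{-1}$ lifts to an $F$-point of $\SL_1(D_1)\times\SL_1(D_2)$, and is $R$-trivial by (R5).

(ii) By restriction and norm we may assume that $F$ is $p$-special. Since $X$ is smooth, $\CH_0(X)$ is generated by the closed points $x$ of the
dense open subset $G$. The field $F(x)$ is again $p$-special. By (i) and (R1), the tautological point of $G(F(x))$ is rationally equivalent to $1$ on $X_{F(x)}$.
Taking the norm, we get $[x]=[F(x):F]\cdot[1]$. Hence $A_0(X)=0$.
\end{proof}

\end{document}
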